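# Travelling waves on the Heisenberg group at every speed: explicit ground states, uniqueness and a stability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gassot proved that radial ground-state travelling waves of the cubic Schrödinger equation on $\mathbb H^1$ are unique when the speed is close to $1$. We determine all ground states of the energy-critical equation on $\mathbb H^n$, for every $n$ and every speed $|\beta|<n$, with no symmetry assumption. They are explicit, unique up to symmetries, and nondegenerate. They are linearly unstable for $|\beta|<n/\sqrt{2n+1}$ and conditionally orbitally stable above this speed. The main tool is a sharp Sobolev inequality with remainder, which extends the Frank–Lieb inequality to CR-invariant operators with unequal weights.

## 1. Introduction

### 1.1 Setting

Let $\mathbb H^n=\mathbb C^n\times\mathbb R$, with product $(w,s)(w',s')=(w+w',s+s'+2\operatorname{Im}w\cdot\bar w')$, dilations $\delta_\alpha(w,s)=(\alpha w,\alpha^2s)$ and Lebesgue measure. Put
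$$Z_r=\partial_{w_r}+i\bar w_r\partial_s,\qquad \Delta=\tfrac12\sum_{r=1}^n(Z_r\bar Z_r+\bar Z_rZ_r),\qquad D=-i\partial_s .$$
Functions are complex-valued, and $\langle u,v\rangle=\operatorname{Re}\int u\bar v$. The space $\dot H^k$ has norm $\|(-\Delta)^{k/2}u\|_2$. The Folland–Stein embedding is $\dot H^1\subset L^p$, with $p=2+2/n$.

The function $u(w,s+\beta t)$ solves
$$i\partial_tu-\Delta u=|u|^{p-2}u \tag{1}$$
exactly when
$$L_\beta u=|u|^{p-2}u,\qquad L_\beta=-\Delta-\beta D. \tag{2}$$
For $|\beta|<n$, the form $\mathcal E_\beta(u)=\langle L_\beta u,u\rangle$ is equivalent to $\|u\|_{\dot H^1}^2$. The conserved energy and momentum of (1) are
$$H(u)=\tfrac12\|u\|_{\dot H^1}^2-\tfrac1p\|u\|_p^p,\qquad P(u)=\tfrac12\langle Du,u\rangle .$$
The $\dot H^1$ solutions of (2) are the critical points of the $C^2$ functional $S_\beta=H-\beta P$. Their *Morse index* is the real index of its Hessian. A *ground state* is a nonzero solution that minimises $\mathcal E_\beta(u)/\|u\|_p^2$.

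### 1.2 Previous results

Gassot [G1] considered $n=1$ and radial functions, with the normalisation $Q=u/\sqrt{1-\beta}$. She proved that radial ground states exist for $|\beta|<1$. Her main theorem gives an unspecified $\beta_*<1$ such that, for $\beta_*<\beta<1$, they are unique up to symmetries and smooth in $\beta$. As $\beta\to1$ they converge in each $\dot H^k$, $k\ge1$, to
$$Q_+=\frac{\sqrt2\,i}{s+i|w|^2+i},$$
at the rate $O((1-\beta)^\kappa)$ for every $\kappa<1/4$. The proof is perturbative and uses numerically evaluated integrals. In [G2], again for radial data and $\beta$ near $1$, she constructs global weak solutions that stay near the orbit of the wave. To my knowledge these are the best results for $\beta\neq0$.

For $\beta=0$, the ground states were found by Jerison and Lee [JL]. Frank and Lieb [FL] extended this to fractional orders, and other proofs are in [HW, Y]. Nondegeneracy is in [MU], remainder estimates are in [Lo, LZ, CLTW], and H-type groups are treated in [Ya]. These results concern real operators and do not cover $L_\beta$ with $\beta\ne0$.

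### 1.3 New results

Set
$$N=n+1,\qquad \omega=\frac{\pi^{n+1}}{4^n\,n!},\qquad \rho=1+|w|^2-is,\qquad \vartheta=\arctan\frac{s}{1+|w|^2},$$
and
$$W_\beta=(n^2-\beta^2)^{n/2}\,U_\beta,\qquad U_\beta=\rho^{-\frac{n+\beta}2}\bar\rho^{-\frac{n-\beta}2}=|\rho|^{-n}e^{i\beta\vartheta}.$$
Let $\mathcal G_\beta$ be the orbit of $W_\beta$ under the symmetries of (1):
$$\mathcal G_\beta=\{x\mapsto e^{i\theta}\alpha^nW_\beta(\delta_\alpha(x_0^{-1}x)):\ \theta\in\mathbb R,\ \alpha>0,\ x_0\in\mathbb H^n\}.$$
Let $T$ be its tangent space at $W_\beta$. Let $\mathcal L=S_\beta''(W_\beta):\dot H^1\to\dot H^{-1}$ be the linearised operator.

**Theorem A.** *Let $n\ge1$ and $|\beta|<n$.*

1. *The set of ground states is exactly $\mathcal G_\beta$. There is $c_n>0$, independent of $\beta$, such that for all $u\in\dot H^1$,*
$$\mathcal E_\beta(u)-(n^2-\beta^2)\,\omega^{1/N}\|u\|_p^2\ \ge\ c_n\inf_{\tau\ge0,\ g\in\mathcal G_\beta}\mathcal E_\beta(u-\tau g).$$
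*The left side vanishes on the multiples of $\mathcal G_\beta$.*
2. *Every $\dot H^1$ solution of (2) with Morse index one belongs to $\mathcal G_\beta$.*
3. *The kernel of $\mathcal L$ is $T$, which has dimension $2n+3$. If $h$ is orthogonal to $W_\beta$ and $T$ for the real inner product given by $\mathcal E_\beta$, then*
$$\langle\mathcal Lh,h\rangle\ge\frac1{n+2}\,\mathcal E_\beta(h).$$
*This is the best constant independent of $\beta$.*

The range of speeds is optimal: for $|\beta|\ge n$ we shall see that $\mathcal E_\beta(U_\beta)=(n^2-\beta^2)\omega\le0$.

In particular, the main theorem of [G1] holds with $\beta_*=-1$ and with a linear rate.

**Corollary B.** *Let $n=1$. For every $\beta\in(-1,1)$, the radial ground states of [G1] are, up to phase, dilation and translation in $s$,*
$$Q_\beta=\frac{\sqrt{1+\beta}}{(1+|w|^2-is)^{\frac{1+\beta}2}\,(1+|w|^2+is)^{\frac{1-\beta}2}}.$$
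*For each $k\ge1$, this formula is real-analytic in $\beta\in(-1,\infty)$ with values in $\dot H^k$. In that space,*
$$Q_\beta=Q_+-(1-\beta)\left(\tfrac14+i\vartheta\right)Q_++O((1-\beta)^2).$$

We also find the speed at which stability changes. Distances below are taken in $\dot H^1$.

**Theorem C.** *Let $\beta_c=n/\sqrt{2n+1}$, so that $\beta_c=1/\sqrt3$ on $\mathbb H^1$.*

1. *Let $\beta_c<|\beta|<n$. There are $\varepsilon_0,C>0$ with the following property. Let $I\ni0$ be an interval, and let $u\in C(I;\dot H^1)$ be a solution of (1) that conserves $H$ and $P$, with $\operatorname{dist}(u(0),\mathcal G_\beta)\le\varepsilon_0$. Then*
$$\sup_{t\in I}\operatorname{dist}(u(t),\mathcal G_\beta)\le C\operatorname{dist}(u(0),\mathcal G_\beta).$$
2. *Let $|\beta|<\beta_c$. The linearisation of (1) in the moving frame, $i\partial_th+\mathcal Lh=0$, has a solution $e^{\mu t}h_0$ with $\mu>0$ and $h_0\in\dot H^1\cap L^2$ radial and nonzero.*
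3. *For $|\beta|<n$, the wave $W_\beta$ is a local minimiser of $H$ at fixed $P$ if and only if $|\beta|>\beta_c$.*

Part 1 is conditional in the usual sense. Well-posedness of (1) in $\dot H^1$ is not known, and we do not construct solutions as [G2] does.

Theorem A comes from an inequality valid at all fractional orders. Let $\mathbb S\subset\mathbb C^N$ be the unit sphere with its probability measure. Write $L^2(\mathbb S)=\bigoplus H_{jk}$, where $H_{jk}$ consists of the harmonic polynomials of bidegree $(j,k)$. Let $f_{jk}$ be the component of $f$ in $H_{jk}$, and put $(a)_j=a(a+1)\cdots(a+j-1)$.

**Theorem D.** *Let $a,b>0$ with $\nu=a+b<N$. Put $\gamma=N-\nu$ and $p=2N/\nu$, and define*
$$E(f)=\sum_{j,k\ge0}\lambda_{jk}\|f_{jk}\|_2^2,\qquad \lambda_{jk}=\frac{(a+\gamma)_j\,(b+\gamma)_k}{(a)_j\,(b)_k},$$
$$\mathcal M=\{c\,(1-\zeta\cdot\bar\eta)^{-a}(1-\bar\zeta\cdot\eta)^{-b}:\ c\in\mathbb C,\ \eta\in\mathbb C^N,\ |\eta|<1\}.$$
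*There is $c_{n,\nu}>0$, depending only on $n$ and $\nu$, such that whenever $E(f)<\infty$,*
$$E(f)-\|f\|_p^2\ \ge\ c_{n,\nu}\inf_{g\in\mathcal M}E(f-g).$$
*Moreover, $E(f)=\|f\|_p^2$ if and only if $f\in\mathcal M$.*

For $a=b$ this is the inequality of [FL] with the remainder of [LZ]. The new case is $a\ne b$.

### 1.4 Method and credit

The function $U_\beta$ is the regularised fundamental solution of $L_\beta$ used by Folland and Stein [FS]. Invariant operators with unequal weights are also known [GG, Y].

We follow the Frank–Lieb method of combining Hersch's centring argument with a second variation, in the direct form of Case [C] and Yan [Y]. Identity (4) below is Yan's commutator identity, which he applies with $a=b$.

Two ingredients are added here.

- The real multipliers of those papers lose a factor $(a+b)^2/4ab$. We use the complex multipliers $a\,\zeta\cdot\bar\xi+b\,\bar\zeta\cdot\xi$, which lose nothing.
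- We apply them to almost minimisers. This avoids concentration-compactness and gives constants that remain uniform as $a\to0$ or $b\to0$.

The local remainder estimate follows Bianchi and Egnell [BE]. Theorem C rests on the slope criterion of Grillakis, Shatah and Strauss [GSS]; we prove directly the versions we need.

## 2. Proof of Theorem D

In this section $p=2N/\nu$, so $p-2=2\gamma/\nu$. Constants $C$ depend only on $n$ and $\nu$. Write $\mathcal H=\{f:E(f)<\infty\}$ and $f^\perp=f-f_{00}$, and let $E(\cdot,\cdot)$ be the Hermitian form of $E$. Polynomials are dense in $\mathcal H$.

For fixed $a,b$ we have $\lambda_{jk}\asymp(1+j)^\gamma(1+k)^\gamma$. So $\mathcal H$ is the Folland–Stein space of order $\gamma$, which embeds in $L^p$ (for instance by the case $a=b$, proved in [FL]). We use only the consequence
$$0<\mu:=\inf_{f\ne0}E(f)/\|f\|_p^2\le1,$$
where the upper bound comes from $f=1$.

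Let $Y\in H_{jk}$ and $m=j+k+n$. The polynomial $\zeta_lY-m^{-1}|\zeta|^2\bar\partial_lY$ is harmonic. Hence, on $\mathbb S$,
$$\zeta_lY=\Big(\zeta_lY-\frac1m\bar\partial_lY\Big)+\frac1m\bar\partial_lY\ \in\ H_{j+1,k}\oplus H_{j,k-1}. \tag{3}$$
The conjugate formula holds for $\bar\zeta_lY$.

### 2.1 Multiplication by coordinates

**Lemma 1.** *For $f\in\mathcal H$,*
$$\sum_{l=1}^NE(\zeta_lf)\le\Big(1+\frac\gamma a\Big)E(f)-\frac{\gamma}{a(N+1)}E(f^\perp).$$
*The same holds with $\bar\zeta_l$ and $b$ in place of $\zeta_l$ and $a$.*

*Proof.* Let $A$ act on $H_{jk}$ as $\lambda_{jk}$. By (3) and Euler's identity $\sum\bar\zeta_l\bar\partial_lY=kY$,
$$\sum_l\bar\zeta_lA(\zeta_lY)=\Big(\frac{j+n}m\lambda_{j+1,k}+\frac km\lambda_{j,k-1}\Big)Y,$$
where the last term is absent if $k=0$. We have
$$\frac{\lambda_{j+1,k}}{\lambda_{jk}}=1+\frac\gamma{j+a},\qquad \frac{\lambda_{j,k-1}}{\lambda_{jk}}=1-\frac\gamma{k+n-a},$$
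and $(j+n)(k+n-a)-k(j+a)=(n-a)m$. Therefore
$$\sum_l\bar\zeta_lA(\zeta_lY)=\Big(1+\frac\gamma a\kappa_{jk}\Big)\lambda_{jk}Y, \tag{4}$$
where
$$\kappa_{j0}=\frac a{j+a},\qquad \kappa_{jk}=\frac a{j+a}\cdot\frac{n-a}{k+n-a}\quad(k\ge1).$$
Here $\kappa_{00}=1$. Since $0<a<N$, all denominators are positive, and every other $\kappa_{jk}$ is at most $N/(N+1)$.

This proves the first inequality for polynomials, and then on $\mathcal H$ by density. Complex conjugation exchanges $a$ and $b$ and gives the second. ∎

For $\xi\in\mathbb C^N$ and $h\in\mathbb C$, define
$$\phi_\xi(\zeta)=a\,\zeta\cdot\bar\xi+b\,\bar\zeta\cdot\xi,\qquad q(h)=|h|^2+(p-2)(\operatorname{Re}h)^2 .$$
Let $\operatorname{Av}$ denote the average over the $4N$ vectors $\xi=\pm e_l,\pm ie_l$. Put
$$K=\frac{a^2+b^2+\gamma\nu}{N}\le\nu,\qquad K'=\frac{\gamma\nu}{N(N+1)}.$$
The cross terms cancel in the average, so Lemma 1 gives
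$$\operatorname{Av}E(\phi_\xi f)=\frac1N\sum_l\big(a^2E(\zeta_lf)+b^2E(\bar\zeta_lf)\big)\le K\,E(f)-K'E(f^\perp). \tag{5}$$
On $\mathbb S$ we also have $\operatorname{Av}|\phi_\xi|^2=(a^2+b^2)/N$ and $\operatorname{Av}(\operatorname{Re}\phi_\xi)^2=\nu^2/(2N)$. Thus
$$\operatorname{Av}q(\phi_\xi)=K\quad\text{at every point of }\mathbb S. \tag{6}$$
The proof rests on the same constant $K$ appearing in (5) and (6).

### 2.2 Invariance and centring

For $\xi\in\mathbb S$ and $t\in\mathbb R$, write $z=\zeta\cdot\bar\xi$ and set
$$J_t=\cosh t+z\sinh t,\qquad g_t(\zeta)=\frac{\zeta-z\xi+(z\cosh t+\sinh t)\xi}{J_t},$$
$$\pi_{t,\xi}f=J_t^{-a}\bar J_t^{-b}\,f\circ g_t .$$
The $g_t$ form a one-parameter group of automorphisms of the ball, with Jacobian $|J_t|^{-2N}$ on $\mathbb S$ [R]. Since $\operatorname{Re}J_t>0$ and $J_{t+t'}=J_t\cdot(J_{t'}\circ g_t)$, the maps $\pi_{t,\xi}$, for fixed $\xi$, form a group of isometries of $L^p$. Note that
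$$\mathcal M=\{c\,\pi_{t,\xi}1\},\qquad \partial_t\pi_{t,\xi}1\big|_{t=0}=-\phi_\xi .$$
Call $f$ *centred* if $\int\zeta\,|f|^p=0$.

**Lemma 2.** *Each $\pi_{t,\xi}$ preserves $E$. For every nonzero $f\in\mathcal H$, some $\pi_{t,\xi}f$ is centred.*

*Proof.* By unitary invariance, take $\xi=e_N$. The generator $G$ of the group acts on $Y\in H_{jk}$ by
$$GY=\partial_NY+\bar\partial_NY-(j+a)\zeta_NY-(k+b)\bar\zeta_NY .$$
By (3), $GY$ has components only in $H_{j\pm1,k}$ and $H_{j,k\pm1}$, and
$$(GY)_{j+1,k}=-(j+a)(\zeta_NY)_{j+1,k},\qquad (GY)_{j-1,k}=(j+n-b)(\bar\zeta_NY)_{j-1,k}.$$
For $Y'\in H_{j+1,k}$, using $N-b=a+\gamma$, we obtain
$$E(GY,Y')+E(Y,GY')=\big[(j+a+\gamma)\lambda_{jk}-(j+a)\lambda_{j+1,k}\big]\int\zeta_NY\overline{Y'}=0 .$$
The case $Y'\in H_{j,k+1}$ is symmetric. So $G$ is skew for $E$ on polynomials, and hence on $C^\infty(\mathbb S)$. It follows that $E(\pi_{t,\xi}f)$ is constant in $t$ for smooth $f$, and then for all $f\in\mathcal H$ by density.

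Now let $\|f\|_p=1$. On the open unit ball, define the continuous map
$$\Phi(\xi\tanh t)=\int\zeta\,|\pi_{t,\xi}f|^p=\int g_{-t}(\zeta)\,|f|^p\qquad(t\ge0).$$
If $\xi\tanh t\to\xi_0\in\mathbb S$, then $g_{-t}(\zeta)\to-\xi_0$ for all $\zeta\ne\xi_0$. So $\Phi$ extends continuously to the closed ball, with boundary values $-\mathrm{id}$. By Brouwer's theorem it has a zero. ∎

### 2.3 The sharp constant and the equality cases

For $|h|\le1/2$,
$$|1+h|^p=1+p\operatorname{Re}h+\tfrac p2\,q(h)+O(|h|^3). \tag{7}$$
Let $f$ be centred with $\|f\|_p=1$, and let $0<t\le1/(2N)$. For $|\xi|=1$ we have $|\phi_\xi|\le N$ and $\int\phi_\xi|f|^p=0$. Hence
$$\|(1+t\phi_\xi)f\|_p^2\ge1+t^2\int q(\phi_\xi)|f|^p-Ct^3 .$$
Apply the definition of $\mu$ to $(1+t\phi_\xi)f$ and average. The terms linear in $t$ cancel, so (5) and (6) give
$$\mu(1+Kt^2-Ct^3)\le(1+Kt^2)E(f)-K't^2E(f^\perp).$$
With $\varepsilon=E(f)-\mu$, this implies $K'E(f^\perp)\le2\varepsilon t^{-2}+Ct$. Take $t=\varepsilon^{1/3}$, or let $t\to0$ if $\varepsilon=0$. We obtain
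$$E(f^\perp)\le C\varepsilon^{1/3}\qquad\text{whenever }\varepsilon\le(2N)^{-3}. \tag{8}$$

By Lemma 2 there is a centred minimising sequence with $\|f\|_p=1$. Along it, $E(f^\perp)\to0$ by (8), and so $\|f^\perp\|_p\to0$ because $\mu>0$. Thus $|f_{00}|\to1$. Since $E(f)\ge|f_{00}|^2$, we conclude that $\mu=1$.

By (8), a centred minimiser is constant. Lemma 2 then shows that the equality set is exactly $\mathcal M$. In particular, $\mathcal M$ is invariant under every $\pi_{t,\xi}$.

### 2.4 The spectral gap

Define
$$B(h)=E(h)-\int q(h),\qquad T_0=\{ic+\phi_\xi:\ c\in\mathbb R,\ \xi\in\mathbb C^N\}.$$
Orthogonality below refers to $\operatorname{Re}E(\cdot,\cdot)$.

**Lemma 3.** *The real quadratic form $B$ has index one and kernel $T_0$. If $h\perp\mathbb R\oplus T_0$, then*
$$B(h)\ge\frac\gamma{N+1}E(h).$$
*For fixed $\nu$, no larger constant works for all $a,b$.*

*Proof.* The spaces $H_{jj}$ and $H_{jk}\oplus H_{kj}$ ($j>k$) are invariant under conjugation. They are therefore mutually orthogonal for both $E$ and $B$, and we treat each in turn.

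On $H_{00}$ we have $B(h)=-(p-2)(\operatorname{Re}h)^2$.

On $H_{jj}$ with $j\ge1$, we have $q(h)\le(p-1)|h|^2$ and
$$\lambda_{jj}\ge\lambda_{11}=1+\frac{\gamma N}{ab}\ge1+\frac{4\gamma N}{\nu^2}=(p-1)^2 .$$
So $B/E\ge1-\frac1{p-1}=\frac{2\gamma}{N+\gamma}\ge\frac\gamma N$.

For $j>k$, write $h=x+\bar y$ with $x,y\in H_{jk}$. Then $E(h)=\lambda_{jk}\|x\|_2^2+\lambda_{kj}\|y\|_2^2$, and
$$\begin{aligned}\int q(h)&=\|x\|_2^2+\|y\|_2^2+\frac\gamma\nu\|x+y\|_2^2\\&=\lambda_{10}\|x\|_2^2+\lambda_{01}\|y\|_2^2-\frac{\gamma}{\nu ab}\|bx-ay\|_2^2 .\end{aligned}$$
If $j\ge2$, then
$$\frac{\lambda_{10}}{\lambda_{jk}}\le\frac{\lambda_{10}}{\lambda_{20}}=1-\frac\gamma{a+\gamma+1}\le1-\frac\gamma{N+1}.$$
The same final bound holds for $\lambda_{01}/\lambda_{kj}$. This gives the estimate on these blocks.

If $(j,k)=(1,0)$, then $B(h)=\frac\gamma{\nu ab}\|bx-ay\|_2^2$, whose kernel is $\{\phi_\xi\}$. The orthogonal complement of this kernel is given by $(a+\gamma)x+(b+\gamma)y=0$. On it,
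$$\frac{B(h)}{E(h)}=\frac\gamma\nu\Big(\frac a{b+\gamma}+\frac b{a+\gamma}\Big)\ge\frac\gamma N .$$

Finally, on $H_{20}$ we have $B/E=1-(1+\gamma/\nu)/\lambda_{20}$. This tends to $\gamma/(N+1)$ as $b\to0$ with $\nu$ fixed. ∎

### 2.5 The remainder

We may assume that $f$ is centred and $\|f\|_p=1$. Put $\varepsilon=E(f)-1$ and $R=\inf_{g\in\mathcal M}E(f-g)$. Since $R\le1+\varepsilon$, it suffices to treat $\varepsilon\le\varepsilon_1$, for a small $\varepsilon_1=\varepsilon_1(n,\nu)$. By (8), we then have $R\le E(f^\perp)\le C\varepsilon_1^{1/3}\le1/2$.

The functions $\pi_{t,\xi}1$ are unit vectors in $\mathcal H$, so
$$R=E(f)-\sup_{t,\xi}|E(f,\pi_{t,\xi}1)|^2 .$$
As $|t|\to\infty$ they tend to zero in measure, and hence weakly. The supremum is positive, so it is attained.

After applying some $\pi_{t,\xi}$ and a phase, we may assume that a nearest point of $\mathcal M$ is a constant $\tau>0$. Centring is no longer needed. Then
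$$f=\tau(1+h),\qquad h\perp\mathbb R\oplus T_0,\qquad \tau^2E(h)=R,\qquad \tau^2=E(f)-R\ge\tfrac12 .$$

Let $r=\min(3,p)>2$. The error in (7) is at most $C(|h|^r+|h|^p)$ for all $h\in\mathbb C$. Also $\int h=0$ and $\|h\|_r^2\le\|h\|_p^2\le E(h)\le1$. By concavity of $x\mapsto x^{2/p}$,
$$\|1+h\|_p^2\le1+\int q(h)+CE(h)^{r/2}.$$
Since $E(h)\le C\varepsilon_1^{1/3}$, Lemma 3 gives, for small $\varepsilon_1$,
$$\varepsilon\ge\tau^2\big(B(h)-CE(h)^{r/2}\big)\ge\frac{\gamma}{2(N+1)}R .$$
This proves Theorem D. ∎

## 3. Proof of Theorem A and Corollary B

From now on,
$$a=\frac{n+\beta}2,\qquad b=\frac{n-\beta}2 .$$
Then $\nu=n$, $\gamma=1$, $4ab=n^2-\beta^2$ and $\lambda_{jk}=(j+a)(k+b)/(ab)$. Since $[Z_r,\bar Z_r]=2D$,
$$L_\beta=-\frac an\sum_rZ_r\bar Z_r-\frac bn\sum_r\bar Z_rZ_r .$$
In particular, $\mathcal E_\beta$ is equivalent to $\mathcal E_0$ when $|\beta|<n$.

### 3.1 The explicit solution

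Write $U=U_\beta=\rho^{-a}\bar\rho^{-b}$. From $\bar Z_r\rho=0$ and $Z_r\rho=2\bar w_r$ we get
$$Z_rU=-\frac{2a\bar w_r}\rho U,\qquad \bar Z_rU=-\frac{2bw_r}{\bar\rho}U .$$
Differentiating once more gives
$$L_\beta U=\Big(\frac{2ab}{\bar\rho}+\frac{2ab}{\rho}-\frac{4ab|w|^2}{|\rho|^2}\Big)U=\frac{4ab}{|\rho|^2}U. \tag{9}$$
Since $|U|^{p-2}=|\rho|^{-2}$, the function $W_\beta$ solves (2).

We have $|w|\le|\rho|^{1/2}$. By induction, any product of $m$ of the fields $Z_r,\bar Z_r$ applied to $U$ is $O(|\rho|^{-n-m/2})$, locally uniformly in $\beta\in\mathbb C$. Also, $|\rho|^{-\kappa}$ is integrable exactly when $\kappa>N$. A cutoff argument, dominated convergence and interpolation in $k$ now show that
$$\beta\mapsto U_\beta\ \text{ is entire with values in }\dot H^k,\text{ for every }k\ge1. \tag{10}$$

### 3.2 The Cayley transform

The Cayley transform $\mathcal C(w,s)=(2w/\rho,\ 2/\rho-1)$ maps $\mathbb H^n$ diffeomorphically onto $\mathbb S\setminus\{-e_N\}$. Its standard Jacobian formula [FL] reads
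$$\int_{\mathbb H^n}|\rho|^{-2N}F\circ\mathcal C=\omega\int_{\mathbb S}F. \tag{11}$$
Together with (9), this gives $\mathcal E_\beta(U_\beta)=(n^2-\beta^2)\omega$ for every real $\beta$.

**Lemma 4.** *For $|\beta|<n$, the map $\mathcal If=U\cdot(f\circ\mathcal C)$ is an isomorphism $\mathcal H\to\dot H^1$, and*
$$\mathcal E_\beta(\mathcal If)=4ab\,\omega\,E(f),\qquad \|\mathcal If\|_p^p=\omega\|f\|_p^p .$$

*Proof.* By (9) and the product rule, $L_\beta(Uv)=4|\rho|^{-2}U\,(ab\,v+Mv)$, where
$$M=\frac{|\rho|^2}4L_\beta+\frac b2\rho\sum_rw_rZ_r+\frac a2\bar\rho\sum_r\bar w_r\bar Z_r .$$
Regard $\zeta=\mathcal C(w,s)$ as a vector-valued function, so that $\zeta+e_N=\frac2\rho(w,1)$. Then
$$\bar Z_r\zeta=0,\qquad L_\beta\zeta=2bD\zeta=\frac{2b}\rho(\zeta+e_N),\qquad Z_r\zeta=\frac2\rho v_r,$$
where $v_r=e_r-\bar w_r(\zeta+e_N)$. Substituting,
$$M\zeta=b\Big[\Big(\frac{\rho+\bar\rho}2-|w|^2\Big)(\zeta+e_N)-e_N\Big]=b\zeta .$$
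By symmetry, $M\bar\zeta=a\bar\zeta$.

We have $\zeta_r=w_r(1+\zeta_N)$ and $|\zeta+e_N|^2=2\operatorname{Re}(1+\zeta_N)$. These identities show that $v_1,\dots,v_n,\zeta$ is an orthonormal basis of $\mathbb C^N$. Hence
$$\frac{|\rho|^2}4\sum_rZ_r\zeta_l\,\overline{Z_r\zeta_m}=\delta_{lm}-\zeta_l\bar\zeta_m .$$
For $Y\in H_{jk}$, the chain rule gives
$$M(Y\circ\mathcal C)=\Big[(bj+ak)Y-\sum_{l,m}(\delta_{lm}-\zeta_l\bar\zeta_m)\partial_l\bar\partial_mY\Big]\circ\mathcal C=(bj+ak+jk)\,Y\circ\mathcal C .$$
Thus
$$L_\beta\mathcal IY=4(j+a)(k+b)\,|\rho|^{-2}\,\mathcal IY. \tag{12}$$

The function $\mathcal IY$ and its first horizontal derivatives obey the same bounds as those of $U$, so $\mathcal IY\in\dot H^1$. The right side of (12) lies in $L^{p'}$, so (12) can be paired with any element of $\dot H^1$. With (11), this proves both identities for polynomials, and then on $\mathcal H$ by density.

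The range of $\mathcal I$ is therefore closed. Suppose that $u\in\dot H^1$ is $\mathcal E_\beta$-orthogonal to it, and write $u=U\cdot(f\circ\mathcal C)$ with $f\in L^p(\mathbb S)$. By (12), $f$ is orthogonal to every $H_{jk}$, so $u=0$. ∎

### 3.3 Proof of Theorem A

*Part 1.* For $\eta=(\eta',\eta_N)$ in the unit ball, put
$$w_0=\frac{\eta'}{1+\eta_N},\qquad s_0=\operatorname{Im}\frac{1-\bar\eta_N}{1+\bar\eta_N},\qquad \alpha^{-2}=\frac{1-|\eta|^2}{|1+\eta_N|^2}.$$
This is the usual bijection from the ball onto $\mathbb H^n\times(0,\infty)$. With $x=(w,s)$ and $x_0=(w_0,s_0)$,
$$\begin{aligned}\frac{\rho\,(1-\mathcal C\cdot\bar\eta)}{1+\bar\eta_N}&=|w|^2-is-2w\cdot\bar w_0+|w_0|^2+\alpha^{-2}+is_0\\&=\alpha^{-2}\rho\big(\delta_\alpha(x_0^{-1}x)\big).\end{aligned}$$
Continuous branches of the powers of this function differ by constant factors. Hence $\mathcal I\mathcal M=\{\tau g:\tau\ge0,\ g\in\mathcal G_\beta\}$.

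The inequality and its equality cases now follow from Theorem D and Lemma 4. The constant does not depend on $\beta$, because $\nu=n$. A nonzero $\tau g$ solves (2) exactly when $\tau=1$.

*Part 2.* Write $u=W_\beta\cdot(f\circ\mathcal C)$. By Lemma 4,
$$S_\beta(u)=(n^2-\beta^2)^N\omega\Big(\tfrac12E(f)-\tfrac1p\|f\|_p^p\Big). \tag{13}$$
Let $f$ be a critical point of the bracket with index one, and let $B_f$ be the Hessian at $f$. Then $f\neq0$, and by Lemma 2 we may assume that $f$ is centred. The Euler–Lagrange equation gives
$$E(f)=\|f\|_p^p,\qquad B_f(f,h)=-(p-2)\int|f|^{p-2}\operatorname{Re}(\bar fh).$$
Thus $B_f(f)<0$ and $B_f(f,\phi_\xi f)=0$. Since the index is one, $B_f(\phi_\xi f)\ge0$. By (5) and (6),
$$0\le\operatorname{Av}B_f(\phi_\xi f)=\operatorname{Av}\Big(E(\phi_\xi f)-\int q(\phi_\xi)|f|^p\Big)\le-K'E(f^\perp).$$
So the centred function is constant. Hence $u$ is a minimiser, and $u\in\mathcal G_\beta$ by part 1.

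*Part 3.* At $f=1$ the Hessian is $B$. The orbit $\mathcal G_\beta$ corresponds to $\{e^{i\theta}\pi_{t,\xi}1\}$, whose tangent space at $1$ is $T_0$. Apply Lemma 3 with $\gamma=1$. ∎

### 3.4 Proof of Corollary B

Since $W_\beta$ is radial, the radial infimum equals the unrestricted one. So the radial ground states are the radial elements of $\mathcal G_\beta$. The modulus of an element of $\mathcal G_\beta$ has a unique maximum, at $x_0$. The element is therefore radial exactly when $w_0=0$.

Dividing $W_\beta$ by $\sqrt{1-\beta}$ gives $Q_\beta=\sqrt{1+\beta}\,U_\beta$, and $Q_1=\sqrt2/\rho=Q_+$. Analyticity and the expansion follow from (10) and
$$\partial_\beta Q_\beta=\Big(\frac1{2(1+\beta)}+i\vartheta\Big)Q_\beta .\qquad∎$$

## 4. Proof of Theorem C

Write $W=W_\beta$, $\dot W=\partial_\beta W_\beta$ and $\mathcal B(h,h')=\langle\mathcal Lh,h'\rangle$. We give $\dot H^1$ the equivalent norm $\mathcal E_\beta^{1/2}$.

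By Lemma 3, $\mathcal B$ has index one and kernel $T$. The operator $L_\beta-\mathcal L:\dot H^1\to\dot H^{-1}$ is compact, because the embedding $\mathcal H\subset L^2(\mathbb S)$ is compact.

By (13),
$$d(\beta):=S_\beta(W_\beta)=\frac\omega{2N}(n^2-\beta^2)^N .$$
Since $W_\beta$ is a critical point, $d'(\beta)=-P(W_\beta)$. Differentiating this identity and (2) in $\beta$, which (10) allows, gives
$$\mathcal L\dot W=DW,\qquad \mathcal B(\dot W)=-d''(\beta)=\omega(n^2-\beta^2)^{n-1}\big(n^2-(2n+1)\beta^2\big). \tag{14}$$

### 4.1 Stability above the threshold

Let $|\beta|>\beta_c$, so that $d''(\beta)>0$. Define
$$F(u)=S_\beta(u)-S_\beta(W)+\frac{(P(u)-P(W))^2}{d''(\beta)} .$$
This functional is $C^2$ and invariant under the symmetries. Both $F$ and $F'$ vanish at $W$.

Decompose $h=\tau\dot W+h'$ with $\mathcal B(\dot W,h')=0$. By (14),
$$F''(W)[h,h]=\mathcal B(h)+\frac{2\,\mathcal B(\dot W,h)^2}{d''(\beta)}=\tau^2d''(\beta)+\mathcal B(h').$$
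Since $\mathcal B(\dot W)<0$ and the index is one, $\mathcal B$ is nonnegative on the hyperplane $\{\mathcal B(\dot W,\cdot)=0\}$. A null vector in this hyperplane is $\mathcal B$-orthogonal to the hyperplane, by Cauchy–Schwarz, and also to $\dot W$. So it lies in $T$.

Thus $F''(W)$ is positive on $T^\perp\setminus\{0\}$. It is a compact perturbation of $\mathcal E_\beta$, so it is coercive on $T^\perp$.

If $u$ is close to $\mathcal G_\beta$, a nearest point of $\mathcal G_\beta$ exists, by the weak convergence argument of §2.5. After a symmetry, $u=W+h$ with $h\perp T$ and $\|h\|=\operatorname{dist}(u,\mathcal G_\beta)$. Taylor's formula gives $C,r_0>0$ such that
$$C^{-1}\operatorname{dist}(u,\mathcal G_\beta)^2\le F(u)\le C\operatorname{dist}(u,\mathcal G_\beta)^2\quad\text{if }\operatorname{dist}(u,\mathcal G_\beta)\le r_0 .$$
Along the solution, $F$ is constant and the distance is continuous. If the initial distance is small enough, the distance can never reach $r_0$. Part 1 follows.

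### 4.2 Constrained minimality

For $|\beta|>\beta_c$, we have $F(u)=H(u)-H(W)$ whenever $P(u)=P(W)$. So §4.1 shows that $W$ is a local minimiser.

Let $0<|\beta|\le\beta_c$. Take $\beta'$ near $\beta$ with $|\beta'|<|\beta|$. Choose $\tau$ near $1$ so that $u=\tau W_{\beta'}$ satisfies $P(u)=P(W_\beta)$. The function $\tau\mapsto S_{\beta'}(\tau W_{\beta'})$ is maximal at $\tau=1$, and $d$ is strictly concave between $\beta'$ and $\beta$. Hence
$$H(u)\le d(\beta')-\beta'd'(\beta)<d(\beta)-\beta d'(\beta)=H(W_\beta).$$
For $\beta=0$, use $u=\tau W_0$ with $\tau\ne1$ near $1$. This proves part 3.

### 4.3 A growing mode below the threshold

Let $|\beta|<\beta_c$, so that $\mathcal B(\dot W)>0$. We seek $\mu>0$ and $h\ne0$ with $\mathcal Lh+i\mu h=0$.

We work in the radial subspaces $X\subset\dot H^1$ and $X^*\subset\dot H^{-1}$. Recall that $X\cap X^*\subset L^2$, and that the duality pairing agrees with the $L^2$ pairing when both arguments are in $L^2$. The kernel of $\mathcal L$ in $X$ is
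$$T_{\rm r}=\operatorname{span}_{\mathbb R}(iW,\ W^\sharp,\ \partial_sW),$$
where
$$W^\sharp=\partial_\alpha\big(\alpha^nW\circ\delta_\alpha\big)\big|_{\alpha=1}=\Big(\frac{2a}\rho+\frac{2b}{\bar\rho}-n\Big)W .$$

**Lemma 5.** *Suppose that $v\in T_{\rm r}$, and that $iv$ belongs to $X^*$ and annihilates $T_{\rm r}$. Then $v\in\mathbb R\,\partial_sW$.*

*Proof.* The vector $\partial_sW$ satisfies the hypotheses, since $i\partial_sW=-\mathcal L\dot W$. So we may assume that $v=c_1iW+c_2W^\sharp$. Note that $v\in L^2$.

If $n=1$, then $W\notin L^2$, while $v/W\to ic_1-c_2$ at infinity. So $c_1=c_2=0$.

If $n\ge2$, then $W,W^\sharp\in L^2$, and scaling gives $\langle W^\sharp,W\rangle=-\|W\|_2^2$. Pairing $iv$ with $iW$ gives $c_2=0$, and pairing it with $W^\sharp$ gives $c_1=0$. ∎

**Step 1: reduction to a scalar equation.** Put
$$\ell=-c\,\mathcal LW=c(p-2)L_\beta W,\qquad \mathcal L_+h=\mathcal Lh+\langle\ell,h\rangle\ell .$$
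By Theorem A(3), we can fix $c>0$ so large that $\mathcal L_+$ is nonnegative on $X$, has kernel $T_{\rm r}$, and is coercive on $T_{\rm r}^\perp$. Write $\mathcal L_+=L_\beta-\mathcal K$, where $\mathcal K:X\to X^*$ is compact.

For $\mu>0$, let $\mathcal R_\mu=(L_\beta+i\mu)^{-1}$. By the spectral theorem for the positive self-adjoint operator $L_\beta$, it maps $X^*$ into $X\cap X^*$. As an operator $X^*\to X$ it has norm at most $1$, is norm-continuous in $\mu$, and tends strongly to $0$ as $\mu\to\infty$. In particular, $\|\mathcal R_\mu\mathcal K\|\to0$ as $\mu\to\infty$.

The real-linear operator $1-\mathcal R_\mu\mathcal K$ is injective on $X$. Indeed, an element $h$ of its kernel lies in $X\cap X^*$ and satisfies $\mathcal L_+h+i\mu h=0$. Pairing with $h$ gives $\langle\mathcal L_+h,h\rangle=0$. Hence $\mathcal L_+h=0$, and so $h=0$.

By the Fredholm alternative, there is a unique $h_\mu\in X\cap X^*$ with $\mathcal L_+h_\mu+i\mu h_\mu=\ell$. It is continuous in $\mu$ with values in $X$, and tends to $0$ as $\mu\to\infty$. Put
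$$m(\mu)=\langle\ell,h_\mu\rangle=\langle\mathcal L_+h_\mu,h_\mu\rangle\ge0 .$$
Then
$$\mathcal Lh_\mu+i\mu h_\mu=(1-m(\mu))\,\ell. \tag{15}$$
It suffices to show that $m$ takes the value $1$.

**Step 2: the limit $\mu\to0$.** Suppose that it does not. Then $0\le m<1$ on $(0,\infty)$.

Write $h_\mu=g_\mu+v_\mu$, with $g_\mu\perp T_{\rm r}$ and $v_\mu\in T_{\rm r}$. By coercivity, $g_\mu$ is bounded in $X$. Along a sequence $\mu\to0$ we therefore have
$$g_\mu\rightharpoonup g,\qquad m(\mu)\to m_0=\langle\ell,g\rangle\in[0,1].$$

Pairing (15) with $\partial_sW=iDW$ gives $\langle DW,h_\mu\rangle=0$. Since $DW=\mathcal L\dot W$ annihilates $T_{\rm r}$, we obtain in the limit
$$\mathcal B(\dot W,g)=\langle DW,g\rangle=0. \tag{16}$$

By (15), $\mu h_\mu$ converges weakly in $X^*$ to some $v$, with $iv=(1-m_0)\ell-\mathcal Lg$. In particular, $iv$ annihilates $T_{\rm r}$. Since $\mu g_\mu\to0$, the function $v$ is also the distributional limit of $\mu v_\mu$. So $v$ lies in the finite-dimensional space $T_{\rm r}$.

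Lemma 5 gives $v=\kappa\,\partial_sW$ for some $\kappa\in\mathbb R$. Thus
$$\mathcal Lg=(1-m_0)\ell+\kappa DW=\mathcal Lg',\qquad g':=-c(1-m_0)W+\kappa\dot W .$$
Hence $g-g'\in T_{\rm r}$. Using (16),
$$\mathcal B(\dot W,g')=0,\qquad \mathcal B(g')=\mathcal B(g)=(1-m_0)m_0\ge0 .$$

We have $\mathcal B(W)<0<\mathcal B(\dot W)$. So $W$ and $\dot W$ span a plane on which $\mathcal B$ has signature $(1,1)$. In this plane, $\mathcal B$ is negative definite on the line $\mathcal B$-orthogonal to $\dot W$. Therefore $g'=0$.

This forces both $m_0=1$ and $g\in T_{\rm r}$. But $g\in T_{\rm r}$ gives $m_0=\langle\ell,g\rangle=0$, a contradiction.

So $m(\mu)=1$ for some $\mu>0$. Then $h_\mu\neq0$, and by (15) the function $e^{\mu t}h_\mu$ solves $i\partial_th+\mathcal Lh=0$. This proves part 2 and completes the proof of Theorem C. ∎
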